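\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\N}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{From a graph to a splash for water waves with constant vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every constant vorticity, zero included, there are two-dimensional gravity
water waves whose surface starts as a graph, overturns, and then touches itself at one point
per period. This settles the graph-to-splash problem of Castro, C\'ordoba, Fefferman, Gancedo
and G\'omez-Serrano. For non-zero vorticity we also show that waves of arbitrarily small
initial slope can overturn.
\end{abstract}

\maketitle

\section{Introduction}

A plunging breaker begins as a graph, turns over, and falls back on itself. Rigorous results
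on these events came long after the local theory of the Cauchy problem, for which we refer to
\cite{KN} in the analytic class and to \cite{Wu} in Sobolev spaces. Castro, C\'ordoba,
Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CL} proved that a graph can turn over.
Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CG1} then proved that a smooth
wave can touch itself in finite time, forming a {\it splash}. See \cite{CS} for
three-dimensional rotational flows, and \cite{FIL} for the absence of splashes between two
fluids.

These two theorems concern different solutions. Each is proved by solving the equations for a
short time from the critical configuration. Since a splash curve is not a limit of graphs, the
splashing waves obtained in this way overhang from the outset. The authors of \cite{CG1} posed
the problem of finding one solution that starts as a graph and ends in a splash. They observed
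such behaviour numerically, and proved a stability theorem \cite{CG2} as the first part of a
computer-assisted approach; see also \cite{GS}. To our knowledge the problem has remained
open. The explicit flows of \cite{ZK} do pinch off bubbles, but they have no gravity and their
velocity is unbounded at infinity. The overhanging and touching waves with constant vorticity
in \cite{CH, DP, HW} are steady.

In this paper we solve the problem, on deep water, for every value of gravity and every
constant vorticity. Our starting point is the observation of Constantin, Ivanov and Prodanov
\cite{CIP}, extending Zakharov's formulation \cite{Z}, that once the linear shear is
subtracted the velocity has a potential which obeys a Bernoulli law. The motion is then
determined by the surface and by the trace of this generalized potential, and the two can be
prescribed independently. We use this freedom in two opposite ways. In Section 3 the surface
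has a narrow trench, and the potential is concentrated on one wall, far above the bottom of
the trench. The difficulty is that the radius of curvature of the bottom is comparable to the
width, so that the bottom could degenerate in the time needed to close the gap. We show that
the moving wall hardly disturbs it. This initial graph is very steep. In Section 4 the
potential is initially zero, and the shear alone overturns graphs of arbitrarily small slope.

\section{Preliminaries}

We take the $y$-axis to point upwards. The water has unit density and infinite depth, and at
time $t$ it fills the region $\Omega(t)$ below a curve $S(t)$, which need not be a graph. The
curve, the velocity $(u,v)$ and the pressure $P$ have period $L$ in $x$. In $\Omega(t)$ we
have
\begin{equation}\label{euler}
\begin{cases}
u_x+v_y=0,\\
u_t+uu_x+vu_y=-P_x,\\
v_t+uv_x+vv_y=-P_y-g,
\end{cases}
\end{equation}
with $g\ge0$. The curve $S(t)$ moves with the fluid, and $P$ is constant on it. The vorticity
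$\omega=v_x-u_y$ is assumed constant. Following \cite{CIP}, we introduce a generalized
potential $\varphi$ and a stream function $\psi$ by
\begin{equation}\label{pot}
u=\varphi_x-\omega y=\psi_y,\qquad v=\varphi_y=-\psi_x .
\end{equation}
We require $\nabla\varphi\to0$ as $y\to-\infty$, so that $\varphi$ is periodic. The function
$\Phi=\varphi+i(\psi+\frac{\omega}{2}y^2)$ is holomorphic in $x+iy$, and for such velocity
fields \eqref{euler} says precisely that
\begin{equation}\label{bern}
\varphi_t+\tfrac12(u^2+v^2)+\omega\psi+P+gy\quad\text{depends only on }t .
\end{equation}

A curve {\it overhangs} if $x$ is not monotone along it. A {\it splash curve} is a regular
curve which is simple except for one point per period, at which two arcs touch with the air
between them. The {\it Taylor sign condition}, which underlies well-posedness in Sobolev
spaces, is $\partial P/\partial n<0$ on $S(t)$, where $n$ is the outward normal.

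Measuring lengths in a unit $\ell$ and velocities in a unit $V$ has the effect
\begin{equation}\label{scale}
(L,\,g,\,\omega)\mapsto(L/\ell,\ g\ell/V^2,\ \omega\ell/V).
\end{equation}
In the computations we may therefore take $L=2\pi$.

\section{The graph-to-splash solution}

We first write the equations on the surface in conformal variables. The resulting forms of the
equations are known: see \cite{D, Wu} for $\omega=0$ and \cite{IT} for constant vorticity. We
derive them from \eqref{bern} in order to fix the notation.

Let $z(\zeta,t)=x+iy$ map $\{\im\zeta<0\}$ conformally onto $\Omega(t)$, with $z-\zeta$
periodic and bounded. Put $w=e^{-i\zeta}$. We regard all functions as functions of
$\zeta=\alpha\in\R$, and write a prime for $\partial_\alpha$ and $[f]$ for the mean. We call
$f$ {\it holomorphic} if it is a power series in $w$. Let $\Pi$ keep the modes $w^n$, $n\ge1$,
and half of the mean, and let $\bar\Pi=I-\Pi$. For real $f$, the function $2\Pi f$ is
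holomorphic with real part $f$. We normalize $z$ by $[z-\alpha]=im(t)$ with $m$ real, and set
$$R=1/z',\qquad F=\varphi_x-i\varphi_y=R\Phi',\qquad \Gamma=u+iv=\bar F-\omega y .$$
The state of the fluid consists of the number $m$ and of the two holomorphic functions
$\log z'$ and $F$, both of mean zero. The map $z$ is recovered as
$\alpha+im+\partial^{-1}(z'-1)$, where $\partial^{-1}$ is the primitive of mean zero.

The surface moves with the fluid if and only if $z_t+bz'=\Gamma$ for a real function $b$.
Since $Rz_t$ is holomorphic with imaginary mean, this amounts to
\begin{equation}\label{kin}z_t=Uz',\qquad U=2i\,\Pi\im(R\Gamma),\qquad b=R\Gamma-U .
\end{equation}
The time derivative of $\Phi$ at a fixed point of space is $\Phi_t-Fz_t$, and
$(\Phi_t-Fz_t)'=z'(F_t-UF')$. Moreover
$$\tfrac12(u^2+v^2)+\omega\psi=\tfrac12|F|^2-\omega y\re F+\omega\im\Phi .$$
By \eqref{bern}, the pressure is therefore constant on $S(t)$ if and only if
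$$\re\big\{z'(F_t-UF')+B'-i\omega Fz'\big\}=0,\qquad B=\Pi\big(|F|^2+2gy-2\omega y\re F\big).$$
The function in braces is holomorphic with mean zero, so it vanishes. We arrive at
\begin{equation}\label{sys}
\begin{cases}
(\log z')_t=U'+U(\log z')',\\
F_t=UF'+i\omega F-RB',\\
m_t=\im[R\Gamma].
\end{cases}
\end{equation}
The first two right-hand sides are holomorphic with mean zero. Conversely, a solution of
\eqref{sys} yields a water wave for as long as $\alpha\mapsto z$ is injective: then $z$ is
conformal by the argument principle, and \eqref{bern} defines $P$. The system \eqref{sys}
itself is unaffected by self-intersections, and we use it to give a meaning to the solution at
the moment of a splash.

Let $D_t=\partial_t+b\partial_\alpha$ be the material derivative. We have $2\Pi y'=-i(z'-1)$
and
$$B'=\Pi(\Gamma F'+\bar\Gamma\bar F')+2g\,\Pi y'-2\omega\,\Pi(y'\re F).$$
Hence the second equation in \eqref{sys} can be written as
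\begin{equation}\label{mat}
D_tF=ig-\omega\im F-iRA,
\end{equation}
with the real function
\begin{equation}\label{A}
A=g-2\im\bar\Pi(\Gamma F')-2\omega\im\Pi(y'\re F)-\omega x'\re F .
\end{equation}
Thus $D_t(u-iv)=ig-iRA$, and \eqref{euler} gives $-\partial P/\partial n=A/|z'|$. We can now
state our main result.\bigskip

{\bf Theorem 1} {\it Let $g\ge0$, $\omega\in\R$ and $L>0$. There are $T>0$ and a water wave
of period $L$ and constant vorticity $\omega$, defined for $0\le t\le T$ and real-analytic in
space, with the following properties.
\begin{itemize}
\item[(i)] $S(0)$ is the graph of a real-analytic function with one crest and one trough per
period.
\item[(ii)] $S(t)$ is a simple curve for $t<T$. It is a graph for small $t$, and it overhangs
for $T/2\le t\le T$.
\item[(iii)] $S(T)$ is a splash curve. At the point of contact the two arcs separate
quadratically, and they collide with non-zero relative normal velocity.
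\item[(iv)] The Taylor sign condition holds for $0\le t\le T$.
\end{itemize}}\bigskip

{\bf Remark} The case $\omega=0$, $g>0$ is the problem of \cite{CG1, CG2}. The initial data
are explicit: see \eqref{data}. For $g>0$ they can be taken with height $O(L)$ and
$|\nabla\varphi|=O(\sqrt{gL}+|\omega|L)$, so there are such waves of arbitrarily small
height.$\hfill\Box$\bigskip

Before the proof we recall the abstract Cauchy--Kovalevskaya theorem, in the form given by
Nishida \cite{N}. Let $X_\rho$, $0\le\rho\le1$, be Banach spaces with $X_\rho\subset X_{\rho'}$
and $\|\cdot\|_{\rho'}\le\|\cdot\|_\rho$ for $\rho'<\rho$. Suppose that $\N(q,t)$ is
continuous, that it maps the unit ball of $X_\rho$ into $X_{\rho'}$ with Lipschitz constant
$M/(\rho-\rho')$, and that $\|\N(0,t)\|_\rho\le M/(1-\rho)$. Then $q_t=\N(q,t)$, $q(0)=0$, has
a solution in the unit ball of $X_{1/2}$ for $0\le t\le c_0/M$, where $c_0>0$ is an absolute
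constant. We need a variant for long times.\bigskip

{\bf Lemma} {\it Let $\N$ be continuous as above for $0\le t\le T$. Suppose that
$\|\N(0,t)\|_{\rho_0}\le\kappa$, and that on the ball of radius $r$ in $X_\rho$
\begin{equation}\label{lip}
\|\N(q,t)-\N(\tilde q,t)\|_{\rho'}\le\Big(M+\frac{\nu}{\rho-\rho'}\Big)\|q-\tilde q\|_\rho,
\qquad 0\le\rho'<\rho\le\rho_0 .
\end{equation}
Let $n\ge T(M+2)/c_0$ be an integer. If $2^n\nu\le\rho_0$ and $0<2^n\kappa<r$, then
$q_t=\N(q,t)$, $q(0)=0$, has a solution on $[0,T]$ with
$\|q\|_{2^{-n}\rho_0}\le2^n\kappa$.}\bigskip

{\it Proof.} Put $\rho_j=2^{-j}\rho_0$ and $t_j=jT/n$. Suppose that $j<n$ and that the solution
has been constructed up to $t_j$, with $\|q(t_j)\|_{\rho_j}\le2^j\kappa$. Take
$(q-q(t_j))/(2^j\kappa)$ as the unknown and $\rho/\rho_j$ as the parameter of the scale. Since
$\nu\le\rho_j$, Nishida's theorem applies with the constant $M+2$. It extends the solution to
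$t_{j+1}$ with $\|q\|_{\rho_{j+1}}\le2^{j+1}\kappa$.$\hfill\Box$\bigskip

We use the Banach algebras $\A_r$ of periodic functions with norm
$\|f\|_r=\sum_n e^{r|n|}|f_n|$, where $f_n$ are the Fourier coefficients. On $\A_r$ the
operators $\Pi$, $\bar\Pi$, $\partial^{-1}$ and complex conjugation have norm at most one, and
\begin{equation}\label{alg}
\|f'\|_{r'}\le\frac{\|f\|_r}{r-r'},\qquad
\|\bar\Pi(fG')\|_r\le\|f'\|_r\|G\|_r\quad\text{for holomorphic }G .
\end{equation}
The second inequality holds because the modes $e^{ik\alpha}$ of $f$ and $e^{-in\alpha}$ of $G$
contribute only when $k\ge n$.\bigskip

{\it Proof of Theorem 1.} Let $\ep>0$ be a small absolute constant, and put
$$a=1-\ep,\qquad \mu=\ep^{3/4},\qquad \delta=\ep/\mu=\ep^{1/4},\qquad p=ae^{i\mu}.$$
Taking $V$ large in \eqref{scale}, we may assume that $L=2\pi$, $0\le g\le1$ and
$|\omega|\le\ep^2$. Below, $c$ and $C$ are positive constants independent of $\ep$, $g$ and
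$\omega$. The initial data are $m=0$ and
\begin{equation}\label{data}
z_0'=\frac{(1-aw)^2}{1-a^2w}=1-w+\frac{\ep^2w}{1-a^2w},\qquad
F_0=-\frac{\ep e^{i\mu}w}{1-pw}.
\end{equation}
The curve $z_0$ is a cycloid whose downward cusps have been opened into trenches of width
about $\pi\ep^2$. The function $F_0$ is concentrated at $\alpha=\mu$, on the right wall.

\medskip
{\it Step 1: the initial data.} Let $d=|1-a^2w|^2$. This is comparable to $\ep^2+\alpha^2$ for
$|\alpha|\le\pi$, and $d\ge2\ep^2$. With $k=1-\ep^2/d\in[\frac12,1]$ we find
\begin{equation}\label{xy}
x_0'=k(1-\cos\alpha)+\frac{\ep^2(1-a^2)}{d}>0,\qquad y_0'=k\sin\alpha .
\end{equation}
This proves (i). Note that $x_0$ is odd and $y_0$ is even.

In the rest of this step all norms are those of $\A_{\ep/2}$. If $|\lambda|\le a$, then
$\|(1-\lambda w)^{-1}\|\le C/\ep$. We have the identities
\begin{gather*}
R_0=\frac{1}{1-aw}\Big(a+\frac{\ep}{1-aw}\Big),\qquad
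\frac{F_0}{1-aw}=\frac{\ep e^{i\mu}}{p-a}\Big(\frac1{1-aw}-\frac1{1-pw}\Big),\\
F_0'=\frac{-iF_0}{1-pw},\qquad
\bar F_0=e^{-2i\mu}\bar w^2\Big(\frac{1-a^2}{1-\bar p\bar w}-pw\Big)F_0 .
\end{gather*}
Since $|p-a|\ge c\mu$, they give
\begin{gather}
\|z_0'\|+\ep\|R_0\|+\ep\|(\log z_0')'\|+\|F_0\|+\ep\|F_0'\|\le C,\label{size}\\
\ep\|R_0F_0\|+\ep\|R_0\bar F_0\|+\ep^2\|R_0F_0'\|\le C\delta .\label{small}
\end{gather}
The gain $\delta$ reflects the fact that $R_0$ and $F_0$ are concentrated at different places.
Finally, inserting $F_0=-(\ep/a)\sum_{n\ge1}(pw)^n$ and summing the series, we obtain
$$A_0:=-2\im\bar\Pi(\bar F_0F_0')=\frac{1}{(1+a)^2}\Big(1-\frac{2a}{\ep}\re F_0\Big),$$
and hence
\begin{equation}\label{A0}
\ep^2\|R_0A_0\|\le C\delta .
\end{equation}

\medskip
{\it Step 2: existence for $0\le t\le4\ep^2$.} Put
$$t=\ep^2\tau,\qquad z'=z_0'e^{\sigma},\qquad F=F_0+\sqrt\delta\,f,\qquad q=(\sigma,f,m).$$
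Here $\sigma$ and $f$ are holomorphic with mean zero. Let $X_\rho$, $0\le\rho\le\frac14$, carry
the norm $\|\sigma\|_{\ep\rho}+\|f\|_{\ep\rho}+|m|$. By \eqref{alg}, the operator
$\ep\partial_\alpha$ costs a factor $1/(\rho-\rho')$. We estimate the equations on the unit ball
of $X_\rho$. There the functions $y$, $z'$, $F$ and $\ep R$ are bounded and Lipschitz in $q$,
with values in $\A_{\ep\rho}$ and with constant $C$.

The functions $\ep U$ and $\ep b$ are obtained by applying bounded operators to
$$\ep R\Gamma=e^{-\sigma}\big(\ep R_0\bar F_0+\sqrt\delta\,\ep R_0\bar f-\omega\,\ep R_0y\big).$$
By \eqref{size} and \eqref{small} they are $O(\delta)$ in $\A_{\ep/2}$ at $q=0$, and Lipschitz
with constant $C\sqrt\delta$. Therefore
$$\sigma_\tau=\ep(\ep U)'+(\ep U)\big(\ep(\log z_0')'+\ep\sigma'\big),\qquad
m_\tau=\ep\im[\ep R\Gamma]$$
are $O(\delta)$ at $q=0$, and have Lipschitz constant $C\sqrt\delta/(\rho-\rho')$.

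For $f$ we use \eqref{mat}. Split \eqref{A} as $A=A_0+\sqrt\delta A_1+\delta A_2+A_3$, where
$$A_1=-2\im\bar\Pi(\bar F_0f'+\bar fF_0'),\qquad A_2=-2\im\bar\Pi(\bar ff'),$$
and $A_3$ collects the terms containing $g$ or $\omega$. By the second inequality in
\eqref{alg}, we have $\ep\|A_1\|_{\ep\rho}\le C\|f\|_{\ep\rho}$. For the same reason $A_3$ is
bounded and Lipschitz in $\A_{\ep\rho}$, and $A_3-g=O(|\omega|)$. The equation reads
\begin{align*}
f_\tau={}&-\delta^{-1/2}(\ep b)(\ep F_0')-i(\ep R)(\ep A_1)\\
&-(\ep b)(\ep f')-i\sqrt\delta\,(\ep R)(\ep A_2)\\
&-i\delta^{-1/2}e^{-\sigma}\ep^2R_0A_0+\delta^{-1/2}\ep^2\big(ig-\omega\im F-iRA_3\big).
\end{align*}
The first line is $O(\sqrt\delta)$ at $q=0$, and has Lipschitz constant $C$ with no loss in
$\rho$. The second line vanishes at $q=0$, and has Lipschitz constant
$C\sqrt\delta/(\rho-\rho')$. The third line has size and Lipschitz constant $C\sqrt\delta$, by
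\eqref{A0} and because $\ep\le\delta$.

Thus \eqref{lip} holds with $r=1$, $\rho_0=\frac14$, $M=C$ and $\nu=C\sqrt\delta$, and we may
take $\kappa=C\sqrt\delta$. For small $\ep$ the Lemma provides a solution for $0\le\tau\le4$,
with $q=O(\sqrt\delta)$. Consequently
\begin{equation}\label{sol}
\|F-F_0\|_{c\ep}+\|\Gamma-\bar F_0\|_{c\ep}+\ep\|b\|_{c\ep}\le C\delta .
\end{equation}

\medskip
{\it Step 3: the particle paths.} Let $h_t=b(h,t)$ with $h(\beta,0)=\beta$, and put
$Z(\beta,t)=z(h(\beta,t),t)$. Then $Z$ parametrizes the surface and $Z_t=\Gamma(h,t)$. The
functions in \eqref{sol} extend analytically to $|\im\alpha|<c\ep$, with the same bounds.
Hence $h$ is defined for complex $\beta$ with $|\im\beta|\le c\ep/2$, and
$|h-\beta|\le C\delta\ep$ there. Together with \eqref{size} and Cauchy's estimates, this gives
for real $\beta$
\begin{equation}\label{path}
\big|(\ep\partial_\beta)^j(Z_t-\bar F_0)\big|\le C\delta,\qquad
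\big|(\ep\partial_\beta)^j(Z-z_0-t\bar F_0)\big|\le C\delta\ep^2,\qquad j=0,1,2 .
\end{equation}
In view of \eqref{size} and \eqref{small}, it follows that
\begin{equation}\label{tang}
Z_\beta=z_0'\,(1+O(\delta)).
\end{equation}

\medskip
{\it Step 4: location of self-intersections.} Suppose that $Z(\beta_1,t)=Z(\beta_2,t)$ with
$\beta_1<\beta_2$ and $t\le4\ep^2$. By \eqref{path} we have
$|z_0(\beta_2)-z_0(\beta_1)|\le C\ep^2$. Since $x_0'\ge\frac12(1-\cos\alpha)$, this forces
$\beta_2-\beta_1\le C\ep^{2/3}$.

The integral of $Z_\beta$ over $[\beta_1,\beta_2]$ vanishes, so the directions of $Z_\beta$ on
this interval do not lie in an open half-plane. Recall that $|\arg z_0'|<\pi/2$. By
\eqref{tang}, the interval must contain a point where $\arg z_0'>\pi/2-C\delta$ and a point
where $\arg z_0'<-\pi/2+C\delta$. Now \eqref{xy} shows that
$x_0'\ge|y_0'\tan(\alpha/2)|$ for $|\alpha|<\pi$, and that $x_0'\ge c\ep\ge c|y_0'|$ for
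$|\alpha|\le\ep$. Modulo $2\pi$, the first point therefore lies in $(\ep,C\delta)$ and the
second in $(-C\delta,-\ep)$. As the interval is short, after a shift by a multiple of the
period we have
$$-C\ep^{2/3}\le\beta_1<-\ep,\qquad \ep<\beta_2\le C\ep^{2/3}.$$

In this range $|F_0(\beta)|\le C\ep/(\ep+|\beta-\mu|)$, so that $F_0(\beta_1)=O(\delta)$. Also
$x_0(\ep)\ge c\ep^2$. Hence \eqref{path} gives $\re Z(\beta_1,t)<0$. The particle $\beta_2$ must
then have moved to the left by at least $c\ep^2$. This requires $|F_0(\beta_2)|\ge c$, and so
$|\beta_2-\mu|\le K\ep$ with an absolute constant $K$. Finally,
$|y_0(-\beta_1)-y_0(\beta_2)|\le C\ep^2$, while $y_0$ increases on $(0,\pi)$ with
$y_0'\ge c\mu$ on $[\mu/2,2\mu]$. Thus $|\beta_1+\beta_2|\le C\ep^2/\mu\le\ep$. We conclude
that every self-intersection occurs between the two arcs
$$\beta=\pm(\mu+\ep s),\qquad |s|\le K+1 .$$

\medskip
{\it Step 5: the contact.} We study these arcs for $|s|\le K+3$, in the coordinates
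$$\hat x=\frac{x}{\ep^2},\qquad \hat y=\frac{y-y_0(\mu)}{\mu\ep}.$$
Since $\mu^3=o(\ep^2)$ and $\mu/\ep\to\infty$, we obtain from \eqref{xy} that, as $\ep\to0$,
$$\frac{x_0(\mu)}{\ep^2}=\int_0^\mu\frac{1-a^2}{d}\,d\alpha+o(1)\to\frac\pi2 .$$
On the right arc, \eqref{xy} also gives
$$x_0'=O(\ep^{3/2}),\qquad x_0''=O(\ep^{3/4}),\qquad y_0'=\mu(1+o(1)),\qquad y_0''=O(1).$$
Furthermore, $F_0\to-1/(1+is)$ on the right arc and $F_0\to0$ on the left arc, with all
derivatives in $s$. By \eqref{path}, the right and left arcs converge respectively to
\begin{equation}\label{walls}
(\hat x,\hat y)=\Big(\frac\pi2-\frac{\tau}{1+s^2},\ s\Big)\qquad\text{and}\qquad
(\hat x,\hat y)=\Big(-\frac\pi2,\ s\Big).
\end{equation}
The convergence is in $C^2$ with respect to $s$, uniformly for $0\le\tau\le4$, and the
$\tau$-derivatives converge as well.

For small $\ep$ both arcs are thus graphs over $|\hat y|\le K+2$. The water lies to the right
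of the right arc and to the left of the left arc. The width $G(\hat y,\tau)$ of the air gap
converges, in the same sense, to
$$\pi-\frac{\tau}{1+\hat y^2}.$$
So $G>0$ at $\tau=0$, and there is a first time $\tau_*$ at which $G$ has a zero. As
$\ep\to0$, this time tends to $\pi$ and the zeros of $G(\cdot,\tau_*)$ tend to $0$. Near
$(0,\pi)$ we have $G_{\hat y\hat y}>0$ and $G_\tau<0$. Being non-negative, $G(\cdot,\tau_*)$
therefore has exactly one zero.

Put $T=\ep^2\tau_*$. By Step 4, $S(t)$ is simple for $t<T$, and (iii) holds. By continuity
$S(t)$ is a graph for small $t$. For $\tau\ge1$, \eqref{walls} shows that $x$ decreases along
the right arc at $s=-1$. This proves (ii).

\medskip
{\it Step 6: the Taylor sign.} Expanding $F$ in powers of $w$, one obtains the periodic form of
Wu's identity \cite{Wu},
$$-2\im\bar\Pi(\bar FF')(\alpha)=\frac1{2\pi}\int_{-\pi}^{\pi}
\Big|\frac{F(\alpha)-F(\beta)}{e^{-i\alpha}-e^{-i\beta}}\Big|^2d\beta .$$
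Since $[F]=0$, the right-hand side is at least $\frac14[\,|F|^2]$. By \eqref{sol} we have
$|F|\ge\frac12$ for $|\alpha-\mu|\le\ep$. Hence $A\ge g+c\ep-C|\omega|>0$, because
$|\omega|\le\ep^2$. This is (iv).$\hfill\Box$

\section{Overturning of gentle waves}

We now consider data whose generalized potential vanishes. Fix $\omega\neq0$, a non-constant
real-analytic $2\pi$-periodic function $\eta_0$, and a time $T>0$. If $g=0$, then
\eqref{bern} holds with $\varphi=0$ and constant pressure, whatever the shape of the domain.
The surface $y=\eta_0(x)$ is then simply carried by the shear, and at time $t$ it is the curve
\begin{equation}\label{shear}
s\mapsto\big(s-\omega t\,\eta_0(s),\ \eta_0(s)\big).
\end{equation}
This curve is always simple, and it overhangs for $t>1/\max(\omega\eta_0')$. We show that this
motion persists on $[0,T]$ under weak gravity.

We mark the quantities belonging to \eqref{shear} by a superscript $0$. They are real-analytic
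in $(\alpha,t)$. Indeed, when pulled back by the shear to the initial domain, the function
$\im\zeta$ solves a Dirichlet problem on a fixed analytic domain, for an elliptic operator
whose coefficients are polynomials in $t$. Let $h^0(\beta,t)$ be the flow of $b^0$, and let
$D_t^0=\partial_t+b^0\partial_\alpha$.

Put $\theta=\im\log z'$. Differentiating $z_t+bz'=\Gamma$ gives $D_t\log z'=R\Gamma'-b'$. We
take the imaginary part of this equation and the real part of \eqref{mat}:
\begin{equation}\label{real}
\begin{cases}
D_t^0(\theta-\theta^0)=-(b-b^0)\theta'+\im(R\bar F')+\omega(\sin^2\theta-\sin^2\theta^0),\\
D_t^0\re F=-(b-b^0)\re F'-\omega\im F+A\im R,\\
(m-m^0)_t=\im[R\Gamma-R^0\Gamma^0].
\end{cases}
\end{equation}
On the right we replace $\theta$ and $\re F$ by their parts of mean zero, and recover
$\log z'$ and $F$ from these by applying $2i\Pi$ and $2\Pi$. The resulting $\theta_t$ and
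$\re F_t$ are the imaginary and real parts of the first two right-hand sides of \eqref{sys}.
So the means remain zero, and \eqref{real} is equivalent to \eqref{sys}.

We now compose all functions with $h^0$. Then $D_t^0$ becomes $\partial_t$, and
$\partial_\alpha$ becomes $(h^0_\beta)^{-1}\partial_\beta$. The operator $\Pi$ changes by an
integral operator whose kernel is a multiple of
$$h^0_\beta(\tilde\beta,t)\cot\frac{h^0(\beta,t)-h^0(\tilde\beta,t)}{2}
-\cot\frac{\beta-\tilde\beta}{2},$$
which is real-analytic. Hence there is $\rho_0\in(0,1)$ such that the transformed $\Pi$, the
mean and $\partial^{-1}$ are bounded on $\A_\rho$, uniformly for $\rho\le\rho_0$ and
$0\le t\le T$. We may also assume that the quantities with superscript $0$ are bounded in
$\A_{2\rho_0}$. For $q=(\theta-\theta^0,\,\re F,\,m-m^0)$, let $X_\rho$ carry the norm
$$\|q_1\|_\rho+\|q_2\|_\rho+\|\partial_\beta q_2\|_\rho+|q_3| .$$
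Then \eqref{real} takes the form $q_t=\N_0(q,t)+g\N_1(q,t)$, where $\N_1=(0,\im R,0)$ and
$\N_0(0,t)=0$. Each term loses at most one derivative with respect to this norm. So on the unit
ball of $X_\rho$ the first two $q$-derivatives of $\N_0$ and $\N_1$, with values in
$X_{\rho'}$, are bounded by $C/(\rho-\rho')$. Here $C$ depends on $\omega$, $\eta_0$ and $T$.

The essential point is that the linearization of $\N_0$ at $q=0$ loses no derivative. Denote
variations by a dot. The first component of the linearization is
$$-\dot b\,(\theta^0)'+\im\big(R^0\,\overline{\dot F}{}'\big)+\omega\sin(2\theta^0)\,\dot\theta ,$$
which is bounded in $\A_\rho$ by $C\|\dot q\|_{X_\rho}$, and the third component is clearly
bounded. Since $F^0=0$ and $A^0=0$, the second component is $-\omega\im\dot F+\dot A\im R^0$,
where
$$\dot A=2\omega\im\bar\Pi(y^0\dot F')-2\omega\im\Pi\big((y^0)'\re\dot F\big)
-\omega(x^0)'\re\dot F .$$
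Only the first term of $\dot A$ differentiates $\dot F$. As $\bar\Pi\dot F'=0$, that term is
given by the commutator of $\bar\Pi$ with $y^0$, an integral operator with real-analytic kernel.
After decreasing $\rho_0$ if necessary, the linearization is therefore bounded on $X_\rho$ by a
constant $M$ independent of $\rho$ and $t$.

By Taylor's formula, \eqref{lip} holds for $0<g<1$ with $r=\sqrt g$ and $\nu=C\sqrt g$, and we
may take $\kappa=Cg$. For small $g$ the Lemma yields a solution on $[0,T]$ with $q=O(g)$. Its
surface is uniformly $C^1$-close to \eqref{shear}. It is therefore simple, and it overhangs at
time $T$ if \eqref{shear} does. Finally, \eqref{scale} with $\ell=V=\lambda$ replaces $g$ by
$g/\lambda$ and leaves $\omega$, time and slopes unchanged. We have proved the following
result.\bigskip

{\bf Theorem 2} {\it Let $g\ge0$ and $\omega\neq0$. Let $\eta_0$ be a non-constant
real-analytic periodic function, and let $T>1/\max(\omega\eta_0')$. For all sufficiently large
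$\lambda$ there is a water wave on $[0,T]$, real-analytic in space, with initial surface
$y=\lambda\eta_0(x/\lambda)$ and initial velocity $(-\omega y,0)$. Its surface is a simple
curve for $0\le t\le T$ and overhangs at $t=T$.}\bigskip

{\bf Remark} The initial slope in Theorem 2 can be arbitrarily small, whereas the overturning
waves of \cite{CL} start with an almost vertical tangent. Theorem 2 asserts neither the Taylor
sign condition nor a splash. We do not know whether a graph of small slope can end in a
splash.$\hfill\Box$

\end{document}
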